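# Nonlinear validity of the Whitham modulation equations for equations of Whitham type

Claude

*Autonomous unpublished manuscript*

**Abstract.** Clarke, Marangell and Perkins proved that the Whitham modulation system of $u_t+\partial_x(f(u)+m(D)u)=0$ predicts the long-wave spectrum of a single periodic wave. We prove that it describes exact solutions of the nonlinear equation. Analytic modulations of size $O(1)$ are followed by exact solutions, uniformly in space, for times of order $1/\varepsilon$. No integrability, smallness, hyperbolicity or stability is assumed. Under strict hyperbolicity and spectral stability, the approximation holds on any compact interval of existence of the modulation. We also extend the spectral theorem to dispersion of Benjamin–Ono and fractional type.

## 1. Introduction

Consider
$$u_t+\partial_x\big(f(u)+m(D)u\big)=0,\qquad D=-i\partial_x. \tag{1}$$
Whitham's theory [W] predicts that the parameters of a slowly varying wave train of (1) obey a first-order system of conservation laws.

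### 1.1 Previous results

*Perturbations of one wave.* For convolution kernels with three finite moments, Clarke, Marangell and Perkins [CMP] proved that weak hyperbolicity of the Whitham system is necessary for spectral stability. They also proved that strict hyperbolicity is sufficient for modulational spectral stability. See [JZ, BNR] for local equations, and [BH] for an instability index with fractional dispersion. Jin, Liao and Lin [JLL] deduced nonlinear instability from spectral instability. Bukieda and de Rijk [BR] proved nonlinear stability of KdV cnoidal waves under small localized perturbations. These results do not compare solutions of (1) with solutions of the nonlinear Whitham system.

*Nonlinear validity.* Such comparisons are known in the following settings.

- For plane waves of Schrödinger equations, which gauge symmetry reduces to constants, see [DS, BKS] for analytic data and [BKZ, ST] for Sobolev data.
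- For long waves in a Klein–Gordon–Boussinesq model, see [DKS]. That paper singles out wave trains without gauge symmetry as an essential remaining difficulty.
- For integrable equations, see the small-dispersion asymptotics in [DVZ, BGGM].
- For dissipative systems, see [DSSS, MZ].

To my knowledge, no such theorem was known for a non-integrable dispersive equation whose wave trains are not plane waves.

### 1.2 Setting

Absorbing $m(0)u$ into $f$, we take $m(0)=0$. Put $\omega(\xi)=\xi m(\xi)$. We assume throughout:

**(H)** The function $f$ is real-analytic. The symbol $m$ is real and even, and extends holomorphically from $(0,\infty)$ to a sector $|\arg\zeta|<2\vartheta<\pi/4$. In this sector
$$m(\zeta)=O(|\zeta|^\beta)\quad(\zeta\to0),\qquad m(\zeta)=m_\infty\zeta^\mu+O(|\zeta|^{\mu-\nu})\quad(\zeta\to\infty),$$
where $0<\beta\le2$, $\mu\ge0$, $\nu>0$, and $m_\infty\ne0$ if $\mu>0$.

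We extend $m$ evenly to the opposite sector and put $b=\min(\beta,1)$. The Whitham, generalized KdV, Kawahara, intermediate long wave and Fornberg–Whitham symbols satisfy (H) with $\beta=2$. So does $|\xi|^\mu$ for every $\mu>0$, with $\beta=\min(\mu,2)$.

Let $\langle\cdot\rangle$ denote the mean over $\theta\in\mathbb T=\mathbb R/2\pi\mathbb Z$. A *wave* is a solution $\phi(k(x-ct))$ of (1) with $k>0$ and $\phi\in C^\infty(\mathbb T)$ real, even and nonconstant. Set
$$L=m(kD_\theta)+f'(\phi)-c,\qquad M=\langle\phi\rangle,\qquad P=\tfrac12\langle\phi^2\rangle .$$
When $\mu=0$ we require $L$ to be elliptic, meaning that $m_\infty+f'(\phi)-c$ has no zero. The wave is *nondegenerate* if

**(N)** $LV\in\operatorname{span}\{1,\phi\}$ and $\langle V\rangle=\langle\phi V\rangle=\langle\phi'V\rangle=0$ imply $V=0$.

It is *spectrally stable* if $A=-\partial_x\big(m(D)+f'(\phi(kx))-c\big)$ has purely imaginary spectrum on $L^2(\mathbb R)$.

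Fix a smooth family of nondegenerate waves $(\phi(\cdot\,;p),c(p))$, where $p=(k,M,P)$ ranges over an open set $\mathcal U$. With $G'(u)=uf'(u)$, the Whitham system [BHIS, CMP] is
$$k_T+(kc)_X=0,\quad M_T+\langle f(\phi)\rangle_X=0,\quad P_T+\big\langle G(\phi)+\tfrac12\phi\,\omega'(kD_\theta)\phi\big\rangle_X=0. \tag{2}$$
Denote its characteristic speeds by $\mathrm v_1,\mathrm v_2,\mathrm v_3$. A solution has a phase $\psi$ with $\psi_X=k$ and $\psi_T=-kc$.

An *analytic modulation* is a solution $p$ of (2) on $\mathbb R\times[0,T_*]$ whose range has compact closure $\mathcal C\subset\mathcal U$, and which extends to a bounded holomorphic function on a box
$$\mathbb B_\sigma=\{|\operatorname{Im}X|<\sigma,\ |\operatorname{Im}T|<\sigma,\ -\sigma<\operatorname{Re}T<T_*+\sigma\}.$$
We also require one of the following.

- **Line case.** On $\mathbb B_\sigma$, $|p_X|\le C(1+|X|)^{-\alpha}$ for some $\alpha\in(\frac12,1)$. Different end states are allowed. We put $\mathbb X=\mathbb R$.
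- **Periodic case.** $p$ is $\Lambda$-periodic in $X$. We put $\alpha=0$ and $\mathbb X=\mathbb R/(\Lambda/\varepsilon)\mathbb Z$, and consider only those $\varepsilon$ with $\int_0^\Lambda k\,dX\in2\pi\varepsilon\mathbb Z$.

By the Cauchy–Kovalevskaya theorem, initial data of either kind generate an analytic modulation for some $T_*>0$. Fix an integer $N\ge2\mu+3$.

### 1.3 Results

**Theorem 1.** Let $p$ be an analytic modulation. There are $T_0\in(0,T_*]$ and $C$ such that, for all small $\varepsilon>0$, equation (1) has a classical solution $u^\varepsilon$ on $\mathbb R\times[0,T_0/\varepsilon]$, and there is a phase $\psi^\varepsilon$, with
$$\sup_{x,t}\Big|u^\varepsilon(x,t)-\phi\Big(\frac{\psi^\varepsilon(\varepsilon x,\varepsilon t)}\varepsilon;p(\varepsilon x,\varepsilon t)\Big)\Big|\le C\varepsilon^b,\qquad\|\psi^\varepsilon-\psi\|_{C^1(\mathbb R\times[0,T_0])}\le C\varepsilon^\beta. \tag{3}$$
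In particular, if $\beta=2$, Whitham's uncorrected approximation is uniformly valid:
$$\sup_{x,t}\big|u^\varepsilon(x,t)-\phi\big(\psi(\varepsilon x,\varepsilon t)/\varepsilon;\,p(\varepsilon x,\varepsilon t)\big)\big|\le C\varepsilon .$$

**Theorem 2.** Suppose also that, at every point of $\mathcal C$, system (2) is strictly hyperbolic and the wave is spectrally stable. Then one can take $T_0=T_*$. Moreover, for every $\kappa'>0$ and all sufficiently small $\varepsilon$, each initial value within $e^{-\kappa'/\varepsilon}$ of $u^\varepsilon(0)$ in $H^N(\mathbb X)$ gives a solution satisfying (3).

**Corollary 3.** Let $p\in C([0,T_*];H^2(\mathbb R/\Lambda\mathbb Z))$ solve (2), with values in an open set where (2) is strictly hyperbolic and the waves are spectrally stable. Then there are exact solutions $u^\varepsilon$ on $[0,T_*/\varepsilon]$ and phases $\psi^\varepsilon$ for which both left sides in (3) tend to zero as $\varepsilon\to0$.

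**Theorem 4.** For a nondegenerate wave and small Bloch parameter $\tau\neq0$, the Bloch operator $A^\tau$ of $A$ has exactly three eigenvalues near $0$, namely $-ik\tau(\mathrm v_j-c)+o(\tau)$. Hence the wave is spectrally unstable unless all $\mathrm v_j$ are real. If the $\mathrm v_j$ are real and distinct, these eigenvalues are purely imaginary.

Theorems 1 and 2 are the main results. Theorem 4 gives the conclusion of [CMP] without the three-moment condition and with (N) in place of their kernel hypothesis. Unlike [CMP], we assume analyticity in (H). The data $u^\varepsilon(0)$ contain small correctors, and we make no claim about unprepared data.

The proof uses the phase as a coordinate, in the spirit of [DSSS], and expresses the nonlocal dispersion through an explicit resolvent. We perform $O(1/\varepsilon)$ correction steps on shrinking complex domains, as in Neishtadt's averaging [Ne], using Nagumo's weighted norms. The resulting exponentially small residual beats exponential error growth, an idea known from semiclassical NLS [Th]. Finally we bound the growth rate by freezing coefficients, as [MZ] do for dissipative systems.

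## 2. The family of waves

The operator $L:H^{s+\mu}(\mathbb T)\to H^s(\mathbb T)$ is an invertible operator plus one of lower order. It is therefore Fredholm of index zero, also on even functions, and has elliptic regularity. It is symmetric and $L\phi'=0$.

**Lemma 5.** (a) Each nondegenerate wave lies in a locally unique family parametrized by $(k,M,P)$. The family is analytic with values in every $H^s$.

(b) Let $\Pi e=e-\langle e\rangle\phi_M-\langle\phi e\rangle\phi_P$ and $s\ge0$. For $e=\Pi e\in H^s$, there is a unique $(\dot c,V)\in\mathbb C\times H^{s+\mu+1}$ with
$$\partial_\theta LV-\dot c\,\phi'=e,\qquad\langle V\rangle=\langle\phi V\rangle=\langle\phi'V\rangle=0 .$$
The solution operator is analytic in $p$. If $e$ is even, then $\dot c=0$ and $V$ is odd.

*Proof.* (a) On even functions, apply the analytic implicit function theorem to
$$(\phi,c,a)\mapsto\big(f(\phi)-c\phi+m(kD_\theta)\phi-a,\ \langle\phi\rangle-M,\ \tfrac12\langle\phi^2\rangle-P\big).$$
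Its derivative has index zero and is injective by (N).

(b) We have $\langle\phi_M\rangle=\langle\phi\phi_P\rangle=1$ and $\langle\phi_P\rangle=\langle\phi\phi_M\rangle=0$. Consider the index-zero operator
$$(V,\dot c,a_1,a_2)\mapsto\big(\partial_\theta LV-\dot c\phi'+a_1\phi_M+a_2\phi_P,\ \langle V\rangle,\ \langle\phi V\rangle,\ \langle\phi'V\rangle\big).$$
If its first component is $e$, then $a_1=\langle e\rangle$ and $a_2=\langle\phi e\rangle$. It is thus injective by (N), and hence has an analytic inverse. If $e$ is even, then $(-\dot c,-V(-\theta))$ is also a solution. Uniqueness gives the last claim. ∎

**When (N) holds.** The assumptions of [CMP] are that $(k,M,P)$ parametrize the waves and that $\ker L=\operatorname{span}\{\phi'\}$. Then $L$ maps $\operatorname{span}\{\phi_M,\phi_P\}$ bijectively onto $\operatorname{span}\{1,\phi\}$, and (N) follows.

Next suppose $m$ is strictly monotone on $(0,\infty)$, as for the Whitham equation. For all $k$ and $M$, the Crandall–Rabinowitz theorem gives waves $\phi=M+a\cos\theta+O(a^2)$. As $a\to0$, the compression of $L$ to $\{1,\phi,\phi'\}^\perp$ tends to $m(kD_\theta)-m(k)$ on the modes $|n|\ge2$, which is invertible. So (N) holds for small $a\ne0$, for every $f$.

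For KdV, the additional hypotheses of Theorem 2 hold by [Le, BD].

## 3. The two-scale equation

Fix $s$ sufficiently large in terms of $N$ and $\mu$. Constants never depend on $\varepsilon$ or on the domain parameters $\rho,r$ introduced below.

### 3.1 The phase coordinate

Put $Y=\psi(X,T)$. Since $k$ is bounded below, this map has a holomorphic inverse $X=\Xi(Y,T)$ on a thinner box, and $1+|\Xi|\asymp1+|Y|$. With $\ell=1/k$ we have $\Xi_Y=\ell$ and $\Xi_T=c$. A conservation law $\varrho_T+j_X=0$ becomes $(\ell\varrho)_T+(j-c\varrho)_Y=0$.

For $W=(\ell,c,U)\in\mathbb C^2\times H^{s+\mu+1}(\mathbb T)$, always with $k=1/\ell$, define
$$E_0(W)=\partial_\theta\big(f(U)-cU+m(kD_\theta)U\big),\qquad\mathcal N(W)=\big(\ell,\ \ell\langle U\rangle,\ \tfrac12\ell\langle U^2\rangle\big),$$
$$\mathcal J(W)=\big(-c,\ \langle f(U)-cU\rangle,\ \langle G(U)+\tfrac12U\omega'(kD_\theta)U-\tfrac12cU^2\rangle\big).$$
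Write the waves as $\mathbf W(z)=(\ell,c,\phi)$, where $z=(\ell,\ell M,\ell P)$. Then
$$E_0(\mathbf W(z))=0,\qquad\mathcal N(\mathbf W(z))=z. \tag{4}$$
With $J=\mathcal J\circ\mathbf W$, system (2) becomes $z_T+J(z)_Y=0$. The eigenvalues of $DJ$ are $\varsigma_j=k(\mathrm v_j-c)$.

Let $W^0=\mathbf W(z(Y,T))$ and $\mathsf A=DJ(z(Y,T))$ correspond to the given modulation. Let $\Pi$ and $\mathcal Ge=(0,\dot c,V)$ be given by Lemma 5(b) at $W^0(Y,T)$. After decreasing $\sigma\le1$, all these objects are bounded and holomorphic on $\mathbb B_{2\sigma}$, and
$$|\partial_YW^0|+|\partial_TW^0|\le C\varpi,\qquad\varpi=(1+|\operatorname{Re}Y|)^{-\alpha}.$$
In the periodic case all functions of $Y$ below have period $\int_0^\Lambda k\,dX$.

### 3.2 Domains

Let $K\ge1$ be a large constant, fixed in Lemma 8. We treat two cases together.

- **Case I (general).** Put $d=\sigma-|\operatorname{Im}Y|-K|T|$ and $T_1=\min(T_*,\sigma/2K)$.
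- **Case II (strict hyperbolicity on $\mathcal C$).** Put $T_1=T_*$ and $d=\varrho(\operatorname{Re}T)-|\operatorname{Im}Y|-K|\operatorname{Im}T|$, where
$$\varrho(t)=\sigma e^{-K|t|}\min\Big(1+\frac t\sigma,\ 1-\frac t{T_*+\sigma}\Big).$$

Choose $\rho_*>0$ with $d\ge6\rho_*$ on $\mathbb R\times[0,T_1]$. For $\rho\ge0$, set
$$\mathcal O_\rho=\{d>\rho\},\qquad\|g\|_\rho=\sup_{\mathcal O_\rho}|g|/\varpi .$$
Here $g$ is holomorphic, and $|g|$ is its norm in the relevant target space. Profiles are measured in $H^{s+\mu+1}$ and residuals in $H^s$.

The domains are invariant under real translations of $Y$. Cauchy's estimate gives $\|\partial g\|_{\rho+r}\le Cr^{-1}\|g\|_\rho$ for $\partial=\partial_Y,\partial_T$ and $0<r\le1$.

Let $W=W^0+w$ with $\|w\|_\rho\le\kappa_0$. For $\sigma$ and $\kappa_0$ small, $f(U)$ is defined, and $k$ stays in a compact set $\mathcal K\subset\{|\arg k|\le\vartheta/2\}\setminus\{0\}$. Moreover
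$$|W|\le C,\qquad|\partial^jW|\le C_jr^{-j}\varpi\quad(j\ge1)\qquad\text{on }\mathcal O_{\rho+r}. \tag{5}$$

### 3.3 The dispersion

If $Y_x=\varepsilon k$, then $D_x\big(e^{inY/\varepsilon}g(Y)\big)=e^{inY/\varepsilon}\mathcal D_ng$, where
$$\mathcal D_n=nk+\varepsilon B,\qquad B=-ik\partial_Y .$$
Let $\Gamma$ be the positively oriented boundary of the double sector $|\arg(\pm\zeta)|<\vartheta$. For $\zeta\in\Gamma$ with $\pm\operatorname{Im}\zeta>0$, put
$$R_n(\zeta)g(Y)=-i\int_0^{\pm\infty}\exp\Big(i\int_0^y\big(\zeta\ell(Y-\varepsilon y')-n\big)dy'\Big)(\ell g)(Y-\varepsilon y)\,dy .$$
The exponential has modulus at most $e^{-|\zeta||y|/C}$. On each horizontal line, $R_n(\zeta)g$ is therefore the unique bounded solution $v$ of $(\zeta-\mathcal D_n)v=g$.

Since $\alpha<1$, the mean of $\varpi$ over any interval centred at $Y$ is at most $C\varpi(Y)$. Hence
$$\|R_n(\zeta)g\|_\rho\le C|\zeta|^{-1}\|g\|_\rho, \tag{6}$$
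and the same bound holds without the weight. Writing $U=\sum U_ne^{in\theta}$, define
$$\omega(\mathcal D_n)U_n=\lim_{\tau\downarrow0}\frac1{2\pi i}\int_\Gamma\omega(\zeta)e^{-\tau\zeta^2}R_n(\zeta)U_n\,d\zeta,$$
$$E_\varepsilon(W)=\varepsilon(\ell U)_T+(\partial_\theta+\varepsilon\partial_Y)\big(f(U)-cU\big)+i\ell\sum_ne^{in\theta}\omega(\mathcal D_n)U_n .$$

**Lemma 6.** Let $\|w\|_\rho\le\kappa_0$ and $\varepsilon\le r\le1$. The limits exist, $E_\varepsilon(W)$ is holomorphic in $(Y,T)$ and in $w$, and
$$\|E_\varepsilon-E_0-\varepsilon E_1-\varepsilon^2E_2\|_{\rho+r}\le C(\varepsilon/r)^{1+\beta},\qquad\|E_j\|_{\rho+r}\le Cr^{-j}\quad(j=1,2).$$
Here
$$E_1=(\ell U)_T+(f(U)-cU)_Y+\omega'(kD_\theta)U_Y+\tfrac12\big(\omega'(kD_\theta)\big)_YU .$$
If $U$ is even in $\theta$, then $E_1$ is even and $E_2$ is odd.

*Proof.* Put $\delta=\varepsilon/r$, and let $R^0$ be multiplication by $(\zeta-nk)^{-1}$. For every $j_0\ge1$,
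$$R_n=\sum_{j<j_0}\varepsilon^jR^0(BR^0)^j+\varepsilon^{j_0}R_n(BR^0)^{j_0}. \tag{7}$$
Fix $j_0\ge\mu+4$. The bounds below are uniform in $\tau$, and dominated convergence gives the limits.

*Nonzero modes.* Let $\gamma$ be a closed curve around $\mathcal K$ inside the sector $|\arg\zeta|<\vartheta$. On $\Gamma$ and on $n\gamma$ we have $|\zeta-nk|\ge(|\zeta|+|n|)/C$. By (5) and the Leibniz rule, for $j\ge1$,
$$\|(BR^0)^jU_n\|_{\rho+r}\le Cr^{-j}(|\zeta|+|n|)^{-j}|n|^{-s-\mu-1}.$$
Each term of the sum in (7) is rational in $\zeta$, with its only pole at $nk$. It contributes $\varepsilon^j\mathcal M_{j,n}U_n$, where
$$\mathcal M_{j,n}=\frac1{2\pi i}\oint_{n\gamma}\omega(\zeta)R^0(BR^0)^j\,d\zeta,\qquad\|\mathcal M_{j,n}U_n\|_{\rho+r}\le Cr^{-j}|n|^{-s-j}\quad(j\ge1).$$
By (6) and $|\omega(\zeta)/\zeta|\le C(1+|\zeta|)^\mu$, the remainder contributes at most $C\delta^{j_0}|n|^{-s-j_0}$. These bounds can be summed in $H^s$, because $\sum_{n\neq0}n^{-2}<\infty$. The terms with $j\ge3$ and the remainder are thus $O(\delta^3)=O(\delta^{1+\beta})$.

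Residues give
$$\mathcal M_{0,n}=\omega(nk),\qquad i\ell\mathcal M_{1,n}=\omega'(nk)\partial_Y+\tfrac12nk_Y\omega''(nk).$$
The substitution $\zeta\to-\zeta$ gives $\mathcal M_{j,-n}=(-1)^{j+1}\mathcal M_{j,n}$. Taking $E_2=i\ell\sum_{n\ne0}e^{in\theta}\mathcal M_{2,n}U_n$, we obtain the stated formula and parities.

*The zero mode.* The term $\zeta^{-1}U_0$ integrates to zero by Cauchy's theorem. Subtract it, and split $\Gamma$ at $|\zeta|=\delta$.

On the inner part, (7) with one term bounds what remains by $C\delta|\zeta|^{-2}$. Its contribution is at most $C\delta\int_0^\delta t^{\beta-1}dt\le C\delta^{1+\beta}$.

On the outer part, use (7) with $j_0$ terms. For $1\le j<j_0$, move the contour to the arcs $|\zeta|=\delta$ inside the sectors. Each such term is $O(\delta^{1+\beta})$. The remainder is at most
$$C\delta^{j_0}\Big(\int_\delta^1t^{\beta-j_0}dt+\int_1^\infty t^{\mu-j_0}dt\Big)\le C\delta^{1+\beta}.$$

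Holomorphy follows from the explicit formulas and the uniform bounds. ∎

For large $j$, the function $\omega(\xi)(1+\xi^2)^{-j}$ lies in $H^1(\mathbb R)$, so it is the Fourier transform of an integrable function. This defines $\omega(D)$ on $C_b^{2j}(\mathbb R)$.

**Lemma 7.** Suppose $W$ is real at real points. Then so is $E_\varepsilon(W)$. Suppose also that $\ell=\Xi^\varepsilon_Y$ and $c=\Xi^\varepsilon_T$ for some $\Xi^\varepsilon$, and let $\psi^\varepsilon(\cdot,T)$ be the inverse of $\Xi^\varepsilon(\cdot,T)$. Substitute $Y=\psi^\varepsilon(\varepsilon x,\varepsilon t)$, $\theta=Y/\varepsilon$ and $T=\varepsilon t$. Then $\tilde u=U(\theta,Y,T)$ satisfies
$$\tilde u_t+\partial_x\big(f(\tilde u)+m(D)\tilde u\big)=kE_\varepsilon(W).$$

*Proof.* Fix $T$, and let $Y_x=\varepsilon k$. By uniqueness of bounded solutions,
$$e^{inY/\varepsilon}R_n(\zeta)U_n=(\zeta-D_x)^{-1}\big(e^{inY/\varepsilon}U_n\big).$$
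The operator on the right is convolution with a kernel of $L^1$ norm $1/|\operatorname{Im}\zeta|$. By Cauchy's formula, the contour integral is therefore $\omega(D_x)e^{-\tau D_x^2}$ applied to this mode.

Let $\tau\to0$ and sum over $n$. This identifies $k$ times the last term of $E_\varepsilon$ with $i\omega(D_x)\tilde u$. The same argument applies with $\theta=\theta_0+Y/\varepsilon$ for any real $\theta_0$, which proves reality.

The other terms follow from $\partial_x=k(\partial_\theta+\varepsilon\partial_Y)$, $\partial_t=\varepsilon\partial_T-c\partial_x$ and $\ell_T=c_Y$. ∎

## 4. An exponentially accurate solution

We split the equations into a fast and a slow part, $\mathcal F_\varepsilon=(\Pi E_\varepsilon,S_\varepsilon)$, where
$$S_\varepsilon=\Big(\ell_T-c_Y,\ \ \varepsilon^{-1}\langle E_\varepsilon\rangle,\ \ \varepsilon^{-1}\langle UE_\varepsilon\rangle-\tfrac12\langle U^2\rangle(\ell_T-c_Y)\Big).$$
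Since $\omega$ is odd, $\langle E_0\rangle=\langle UE_0\rangle=0$ for every $W$. Replacing $\varepsilon^{-1}E_\varepsilon$ by $E_1$ gives, by direct calculation,
$$S_0=\partial_T\mathcal N(W)+\partial_Y\mathcal J(W).$$
Put $\mathcal F_0=(\Pi E_0,S_0)$. Then $\mathcal F_0(W^0)=0$.

Write $|(e,g)|_{\rho,r}=\|e\|_{\rho+r}+r\|g\|_{\rho+r}$. For $\|w\|_\rho\le\kappa_0$ and $\varepsilon\le r\le1$, Lemma 6, (4) and (5) give
$$|(\mathcal F_\varepsilon-\mathcal F_0)(W^0+w)|_{\rho,r}\le C(\varepsilon/r)^b,\qquad|\mathcal F_0(W^0+w)|_{\rho,r}\le C.$$
Let $\Phi(w)=\mathcal F_\varepsilon(W^0+w)-D\mathcal F_0(W^0)w$. Cauchy's estimates in the variable $w$ bound the first derivative of $\mathcal F_\varepsilon-\mathcal F_0$ and the second derivative of $\mathcal F_0$. For $\|w\|_\rho,\|w'\|_\rho\le\kappa_0/2$, they yield
$$|\Phi(w')-\Phi(w)|_{\rho,r}\le C\big((\varepsilon/r)^b+\|w\|_\rho+\|w'\|_\rho\big)\|w'-w\|_\rho. \tag{8}$$

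Introduce the Nagumo norms
$$[g]_{\rho,j}=\sup_{\rho'>\rho}(\rho'-\rho)^j\|g\|_{\rho'},\qquad[e,g]_\rho=[e]_{\rho,b}+[g]_{\rho,1+b}.$$
Cauchy's estimate gives $[\partial_Yg]_{\rho,1+b}\le C[g]_{\rho,b}$, with $C$ independent of $K$.

**Lemma 8.** For $K$ large, $D\mathcal F_0(W^0)$ has a linear right inverse $\mathcal Q$ on pairs $(e,g)$ with $e=\Pi e$, and
$$[\mathcal Q(e,g)]_{\rho,b}\le C[e,g]_\rho\qquad(\rho\ge0).$$
It preserves reality, and its $\ell$-component vanishes at $T=0$. If $e$ is even, then $\mathcal Q(e,0)$ has the form $(0,0,V)$.

*Proof.* We first solve
$$q_T+(\mathsf Aq)_Y=g,\qquad q|_{T=0}=0,\qquad[q]_{\rho,b}\le C[g]_{\rho,1+b}. \tag{9}$$

In Case I, radial integration gives $[\int_0^Tg]_{\rho,b}\le(Kb)^{-1}[g]_{\rho,1+b}$. Thus $q\mapsto\int_0^T(g-(\mathsf Aq)_Y)$ is a contraction for large $K$.

In Case II, choose unit eigenvectors of $\mathsf A$ continuously on the real slab. For small $\sigma$ they extend to a bounded holomorphic basis with bounded inverse. In this basis the system reads
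$$(\partial_T+\varsigma_j\partial_Y)q_j=g_j+(\mathsf Bq)_j,$$
with $\mathsf B$ bounded. Take $K\ge1+\sup|\varsigma_j|+\sup|\partial_Y\varsigma_j|$.

From $(Y,T)\in\mathcal O_\rho$, follow the complex characteristic $dY/dT=\varsigma_j$ along the segments $T\to\operatorname{Re}T\to0$. On the first segment, $d$ increases at rate at least $1$. On the second, $\varsigma_j$ is real for real $Y$, so
$$|\operatorname{Im}\varsigma_j|\le K|\operatorname{Im}Y|\le K\varrho.$$
Meanwhile $\varrho$ increases at rate at least $K\varrho+c_0$, for a constant $c_0\in(0,1]$. Thus the path stays in $\mathcal O_\rho$, and $d$ increases along it at rate at least $c_0$.

Let $I$ denote integration along these paths, component by component. It preserves holomorphy, since the paths can be deformed locally. Integrating $(d-\rho)^{-1-b}$ gives $[Ig]_{\rho,b}\le C[g]_{\rho,1+b}$. The paths have bounded length, so the Volterra iterates $(I\mathsf B)^j$ have norm at most $C^j/j!$ for $[\cdot]_{\rho,b}$. Hence $q=\sum_j(I\mathsf B)^jIg$ solves (9).

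Given $(e,g)$, now solve (9) with source $g-\partial_Y\big(D\mathcal J(W^0)\mathcal Ge\big)$, and put
$$\mathcal Q(e,g)=\mathcal Ge+D\mathbf W(z)q .$$
Lemma 5 gives $DE_0(W^0)\mathcal Ge=e$ and $D\mathcal N(W^0)\mathcal Ge=0$. Together with the derivative of (4), this shows that $\mathcal Q$ is a right inverse.

If $e$ is even, then $\mathcal Ge=(0,0,V)$ with $V$ odd. Hence $D\mathcal J(W^0)\mathcal Ge=0$, and $q=0$ when $g=0$. ∎

**Proposition 9.** There is $\kappa>0$ such that, for small $\varepsilon$, there are real $\tilde u$ and $\psi^\varepsilon$ satisfying (3) on $[0,T_1/\varepsilon]$, with $\tilde u$ in place of $u^\varepsilon$, and
$$\sup_t\big\|\tilde u_t+\partial_x(f(\tilde u)+m(D)\tilde u)\big\|_{H^N(\mathbb X)}\le e^{-\kappa/\varepsilon}.$$

*Proof.* Define
$$w^0=0,\qquad F^j=\mathcal F_\varepsilon(W^0+w^j),\qquad w^{j+1}=w^j-\mathcal QF^j.$$
Since $\mathcal Q$ is a right inverse,
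$$F^{j+1}=\Phi(w^{j+1})-\Phi(w^j). \tag{10}$$

*First step.* Apply Lemma 6 with $r=\rho_*$. The odd function $E_2(W^0)$ does not contribute to $S_\varepsilon(W^0)$. Hence
$$F^0=\big(\varepsilon\Pi E_1(W^0),0\big)+O(\varepsilon^\beta)\quad\text{in }\|\cdot\|_{\rho_*},$$
and $\Pi E_1(W^0)$ is even. Lemma 8 gives
$$w^1=\varepsilon(0,0,V_1)+O(\varepsilon^\beta)=O(\varepsilon^b)\quad\text{in }\|\cdot\|_{2\rho_*}. \tag{11}$$
By (8) and (10), $\|F^1\|_{3\rho_*}\le C\varepsilon^{2b}\le C\varepsilon^\beta$.

*Later steps.* Put $h=\varepsilon/\delta_0$ and $\rho_j=3\rho_*+(j-1)h$, where $\delta_0\le\frac12$ is a small constant. We prove by induction that
$$[F^j]_{\rho_j}\le C_12^{-j}\varepsilon^\beta. \tag{12}$$
Choose $C_1$, independently of $\delta_0$, so that this holds for $j=1$. If it holds up to $j$, then Lemma 8 and (11) give
$$[w^{j+1}-w^j]_{\rho_j,b}\le C_22^{-j}\varepsilon^\beta,\qquad[w^j]_{\rho_j,b}+[w^{j+1}]_{\rho_j,b}\le C_3\varepsilon^b,$$
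with $C_2,C_3$ independent of $j$ and $\delta_0$.

For $\rho_{j+1}<\rho\le1$, put $r=(\rho-\rho_j)/2\ge h/2$. Both iterates have $\|\cdot\|_{\rho_j+r}$ norm at most $C_3(2\delta_0)^b$, which is below $\kappa_0/2$ for small $\delta_0$. Then (8) and (10) give
$$|F^{j+1}|_{\rho_j+r,\,r}\le C\delta_0^b\,r^{-b}\,C_22^{-j}\varepsilon^\beta .$$
Since $\rho-\rho_{j+1}\le2r$, we obtain $[F^{j+1}]_{\rho_{j+1}}\le C\delta_0^bC_22^{-j}\varepsilon^\beta$. Choosing $\delta_0$ small proves (12).

*Conclusion.* Stop at $j=\lfloor\rho_*/h\rfloor$ and put $W^\varepsilon=(\ell^\varepsilon,c^\varepsilon,U^\varepsilon)=W^0+w^j$. In the norm $\|\cdot\|_{5\rho_*}$,
$$F^j=O(2^{-\rho_*\delta_0/\varepsilon}),\qquad(\ell^\varepsilon-\ell^0,\ c^\varepsilon-c^0)=O(\varepsilon^\beta),\qquad U^\varepsilon-U^0=O(\varepsilon^b). \tag{13}$$

The first component of $S_\varepsilon$ is linear in $W$, so (10) gives $\ell^\varepsilon_T=c^\varepsilon_Y$ exactly. Also $\ell^\varepsilon=\ell^0$ at $T=0$. Thus $\Xi^\varepsilon=\Xi(Y,0)+\int_0^Tc^\varepsilon$ satisfies the hypothesis of Lemma 7, and $\Xi^\varepsilon-\Xi=O(\varepsilon^\beta)$ in $C^1$. Define $\psi^\varepsilon$ and $\tilde u$ as in that lemma. Then (3) follows from (13). In the periodic case, $\psi^\varepsilon(X+\Lambda,T)-\psi^\varepsilon(X,T)=\int_0^\Lambda k\,dX$, so $\tilde u$ is a function on $\mathbb X$.

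By (13), the quantities $\Pi E_\varepsilon$, $\langle E_\varepsilon\rangle$ and $\langle U^\varepsilon E_\varepsilon\rangle$ are exponentially small. Pair the identity
$$E_\varepsilon=\Pi E_\varepsilon+\langle E_\varepsilon\rangle\phi_M+\langle\phi E_\varepsilon\rangle\phi_P$$
with $U^\varepsilon$. Since $\langle U^\varepsilon\phi_P\rangle=1+O(\varepsilon^b)$, it follows that $\|E_\varepsilon(W^\varepsilon)\|_{5\rho_*}$ is exponentially small. Cauchy's estimates control its derivatives on the real slab. Finally, $\|\varpi\|_{L^2(\mathbb X,dx)}=O(\varepsilon^{-1/2})$, so Lemma 7 gives the residual bound. ∎

## 5. The error estimate

Write $|\cdot|_j$ for the $H^j$ norm in $x$. Put $a=f'(\tilde u)$ and $\tilde c=c^\varepsilon(\psi^\varepsilon(\varepsilon x,\varepsilon t),\varepsilon t)$. The construction gives the following facts, together with as many $x$-derivatives as we need.

**(i)** The function $a$ is bounded. The functions $a_t+\tilde ca_x$, $\tilde c_x$ and $\tilde c_t$ are $O(\varepsilon)$.

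**(ii)** Within distance $3R$ of any point $(y,t')$ in the time slab, $a=a_*+O_R(\varepsilon^b)$. Here $a_*$ is $f'$ of a translate of the exact travelling wave with parameter $p(\varepsilon y,\varepsilon t')\in\mathcal C$.

By ellipticity and the Kato–Rellich theorem, $A=A_p$, with domain $H^{\mu+1}(\mathbb R)$, is a skew-adjoint operator plus multiplication by $-\frac12\partial_xf'(\phi(kx))$. So it generates a group on $L^2$, and
$$\eta_*=\sup\{|\operatorname{Re}\lambda|:\lambda\in\operatorname{spec}A_p,\ p\in\mathcal C\}<\infty .$$

**Proposition 10.** Let $\eta>\eta_*$, and let $\varepsilon$ be small in terms of $\eta$. Suppose $\tilde u+v$ solves (1) on $[0,t_1]\subset[0,T_1/\varepsilon]$, with $v\in C([0,t_1];H^N(\mathbb X))$ and $\sup|v|_N\le\varepsilon$. Then
$$|v(t_1)|_N\le C_\eta e^{\eta t_1}\Delta,\qquad\Delta=|v(0)|_N+e^{-\kappa/\varepsilon}.$$

*Proof.* Put $I_j=\int_0^{t_1}e^{-2\eta t}|v|_j^2\,dt$.

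**Step 1: high frequencies.** Let $w=\partial_x^Nv$ and $\hat a=f'(\tilde u+v)$. The Leibniz rule and Moser's estimates give
$$w_t+i\omega(D)w+\hat aw_x+(N+1)a_xw=g,\qquad|g|_0\le C\big(|v|_{N-1}+\varepsilon|v|_N+\Delta\big).$$
For symmetric $Q$ we have $\frac d{dt}(Qw,w)=(Zw,w)+2(Qw,g)$, where
$$Z=Q_t+[i\omega(D)+\hat a\partial_x,Q]+\hat a_xQ-(N+1)(Qa_x+a_xQ).$$
As usual, this identity is justified by mollification.

We choose $Q$ with $C^{-1}\le Q\le C$ and $Z\equiv0$. Here $\equiv$ means equality modulo operators of norm $O(\varepsilon)$ on $L^2$ and operators of a fixed negative order $-\nu'$. The low-frequency part of $\omega(D)$ is smoothing. By (H), the rest has a smooth symbol of order $\mu+1$. The standard commutator estimates therefore apply, uniformly in the length of the circle.

If $\mu=0$, take $Q=|a+m_\infty-\tilde c|^{2N+1}$. Then (i) gives
$$Z\equiv(Q_t+\tilde cQ_x)+(a+m_\infty-\tilde c)Q_x-(2N+1)a_xQ\equiv0 .$$

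If $\mu>0$, take
$$Q=1+(N+\tfrac12)\big(a\varphi(D)+\varphi(D)a\big).$$
Here $\varphi$ is smooth, even, equal to $1/\omega'$ for large $|\xi|$, and small enough that $\frac12\le Q\le2$. Since $\varphi$ is bounded and $\xi\varphi(\xi)$ is Lipschitz, the Fourier transform gives
$$\|[\hat a-a,\varphi(D)]\partial_x\|_{L^2\to L^2}\le C|\hat a-a|_2\le C\varepsilon.$$
So we may replace $\hat a$ by $a$ in $Z$. The operators $Q-1$, $Q_t$ and $[a\partial_x,Q]$ have order $-\mu$, while $[i\omega(D),Q]\equiv(2N+1)a_x$. Thus $Z\equiv(2N+1)a_x+a_x-2(N+1)a_x=0$.

In both cases
$$\tfrac d{dt}(Qw,w)\le C|v|_N\big(\varepsilon|v|_N+|v|_{N-\nu'}+\Delta\big).$$
Integration by parts also gives $\frac d{dt}|v|_0^2\le C(|v|_0^2+\Delta^2)$. Let $\mathcal E=(Qw,w)+|v|_0^2\asymp|v|_N^2$. By interpolation, for small $\varepsilon$,
$$\mathcal E'\le\eta\mathcal E+C_\eta(|v|_0^2+\Delta^2).$$
Multiplying by $e^{-2\eta t}$ and integrating gives
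$$e^{-2\eta t_1}|v(t_1)|_N^2+I_N\le C_\eta(I_0+\Delta^2). \tag{14}$$

**Step 2: frozen coefficients.** Put $N'=\lceil\mu/2\rceil$, so that $N\ge N'+\mu+1$. We claim that
$$|(\lambda-A_p)^{-1}g|_0\le C_\eta|g|_{N'}\qquad(\operatorname{Re}\lambda\ge\eta,\ p\in\mathcal C). \tag{15}$$
For bounded $\lambda$, this follows from compactness and continuity, after rescaling $x$ by $k$.

For large $\lambda$ we use the indefinite energy; compare [JLL]. Write $A_p=-\partial_xL$, with $L$ now acting on the line, and let $(\lambda-A_p)z=g$. Pairing with $Lz$ gives $\operatorname{Re}\lambda\,(z,Lz)=\operatorname{Re}(g,Lz)$. By Gårding's inequality,
$$|z|_{\mu/2}^2\le C|(z,Lz)|+C|z|^2_{-1-\mu/2}\le C_\eta|g|_{\mu/2}|z|_{\mu/2}+C|z|_{-1-\mu/2}^2 .$$
The equation also gives $|\lambda|\,|z|_{-1-\mu/2}\le|g|_0+C|z|_{\mu/2}$. These two bounds prove (15) for large $|\lambda|$.

Let $\mathcal P_*=\partial_t+\partial_x(m(D)+a_*)$, which equals $\partial_t-A_p$ in a moving frame. For functions $z$ on $\mathbb R\times[0,t_1]$ we deduce
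$$\int_0^{t_1}e^{-2\eta t}|z|_0^2\,dt\le C_\eta\Big(|z(0)|_N^2+\int_0^{t_1}e^{-2\eta t}|\mathcal P_*z|_{N'}^2\,dt\Big). \tag{16}$$
Indeed, extend $g=\mathcal P_*z$ by zero past $t_1$ and continue the solution. In the moving frame, its Laplace transform is
$$(\lambda-A_p)^{-1}\hat g+\lambda^{-1}\big(z(0)+(\lambda-A_p)^{-1}A_pz(0)\big).$$
By (15), this lies in the Hardy space of $\operatorname{Re}\lambda>\eta$, with the required bound. The Paley–Wiener theorem gives (16).

**Step 3: localization.** Take a real $\chi_0\in C_c^\infty(-1,1)$ with $\int\chi_0^2=1$. For $R\ge1$, put
$$\chi=\chi_{y,t'}=R^{-1}\chi_0\Big(\frac{x-y}R\Big)\chi_0\Big(\frac{t-t'}R\Big).$$
In the periodic case, lift $v$ to $\mathbb R$ and let $y$ range over one period. In both cases $\iint|\chi v|_0^2\,dy\,dt'=|v|_0^2$.

Choose $a_*$ by (ii), at $y$ and the point of $[0,t_1]$ nearest to $t'$. With $\mathcal P=\partial_t+\partial_x(m(D)+a)$,
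$$\mathcal P_*(\chi v)=\chi\mathcal Pv+(\chi_t+a\chi_x)v+[i\omega(D),\chi]v+\partial_x\big((a_*-a)\chi v\big).$$
The equation gives $|\mathcal Pv|_{N'}\le C(\varepsilon|v|_N+\Delta)$. For the commutator, use
$$|\omega(\xi+\xi')-\omega(\xi)|\le C|\xi'|(1+|\xi|)^\mu(1+|\xi'|)^\mu .$$
Plancherel's theorem in $x$ and $y$ then gives
$$\iint\big|[\omega(D),\chi]v\big|_{N'}^2\,dy\,dt'\le CR^{-2}|v|_N^2.$$
Apply (16) to $\chi v$ and integrate over $(y,t')$. Using (ii), we obtain
$$I_0\le C_\eta\Delta^2+C_\eta\big(R^{-2}+C_R\varepsilon^{2b}\big)I_N .$$
Choose $R$ large and then $\varepsilon$ small. Substituting into (14) and absorbing $I_N$ proves the proposition. ∎

## 6. Proofs of the nonlinear results

The operator $i\omega(D)$ is skew-adjoint and commutes with derivatives. The standard energy method therefore solves the equation for $v$ locally in $H^N(\mathbb X)$, and the solution continues while $|v|_N$ stays bounded.

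*Proof of Theorem 1.* Use Case I and take
$$v(0)=0,\qquad\eta=\eta_*+1,\qquad T_0=\min(T_1,\kappa/2\eta).$$
While $t\le T_0/\varepsilon$ and $|v|_N\le\varepsilon$, Proposition 10 gives $|v|_N\le Ce^{-\kappa/2\varepsilon}<\varepsilon/2$. By continuity, $v$ exists and obeys this bound on all of $[0,T_0/\varepsilon]$. Proposition 9 now gives (3) for $u^\varepsilon=\tilde u+v$. ∎

*Proof of Theorem 2.* Use Case II, so that $T_1=T_*$. Spectral stability means $\eta_*=0$. We may therefore take $\eta=\min(\kappa,\kappa')/(2T_*)$. The same continuity argument applies whenever $|v(0)|_N\le e^{-\kappa'/\varepsilon}$. ∎

*Proof of Corollary 3.* Let $p^j$ solve (2) with the $j$th Fourier partial sum of $p(0)$ as initial value. This leaves $\int_0^\Lambda k\,dX$ unchanged.

Strictly hyperbolic systems in one dimension are symmetrizable. By $H^2$ well-posedness and persistence of regularity [K], for large $j$ the solution $p^j$ is smooth on a neighbourhood of $[0,T_*]$, and $p^j\to p$ uniformly. Suitably normalized, the phases converge in $C^1$.

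A smooth solution of an analytic strictly hyperbolic system with analytic initial data is analytic [AM]. Hence Theorem 2 applies to each $p^j$. Letting $j=j(\varepsilon)\to\infty$ sufficiently slowly proves the claim. ∎

## 7. Proof of Theorem 4

On $L^2(\mathbb T)$ we have $A^\tau=-k\mathsf T_\tau$, where
$$\mathsf T_\tau=(\partial_\theta+i\tau)(f'(\phi)-c)+i\ell\,\omega(k(D_\theta+\tau)).$$
As operators from $H^{\mu+1}$ to $L^2$,
$$\mathsf T_\tau=\partial_\theta L+i\tau\mathsf T'+o(\tau),\qquad\mathsf T'=f'(\phi)-c+\omega'(kD_\theta).$$
Since $\phi'$ has no zero mode and $L\phi'=0$,
$$\mathsf T_\tau\phi'=i\tau(\omega'-m)(kD_\theta)\phi'+\tfrac i2k\tau^2\omega''(kD_\theta)\phi'+O(\tau^3).$$

The space $\mathcal Z=\operatorname{span}\{\phi',\phi_M,\phi_P\}$ lies in $\ker(A^0)^2$. Suppose $A^0v\in\mathcal Z$. Pairing with $1$ and $\phi$ shows that $A^0v\in\operatorname{span}\{\phi'\}$. Then $Lv\in\operatorname{span}\{1,\phi\}$, and (N) gives $v\in\mathcal Z$. Thus $0$ has algebraic multiplicity three, and $A^\tau$ has exactly three small eigenvalues.

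Put $\lambda=-i\tau\varsigma$. For $w=(\dot\ell,\dot c,V)$ with $\langle\phi'V\rangle=0$, set
$$v=V-\frac{k\dot\ell}{i\tau}\phi',\qquad g=-\dot c-\varsigma\dot\ell,\qquad e_\tau=\ell(\lambda-A^\tau)v+g\phi' .$$
The following operator pencil in $\varsigma$ is equivalent to $(\lambda-A^\tau)\oplus1$:
$$w\mapsto\Big(\Pi e_\tau;\ g,\ \frac{\langle e_\tau\rangle}{i\tau}+Mg,\ \frac{\langle\phi e_\tau\rangle}{i\tau}+Pg\Big).$$
As $\tau\to0$, the expansions above and parity give $e_\tau\to DE_0\,w$, together with
$$\frac{\langle e_\tau\rangle}{i\tau}\to\langle(\mathsf T'-\varsigma\ell)V\rangle,\qquad\frac{\langle\phi e_\tau\rangle}{i\tau}\to\langle\phi(\mathsf T'-\varsigma\ell)V\rangle-\tfrac12k^2\dot\ell\,\langle\phi\,\omega''(kD_\theta)D_\theta\phi\rangle .$$
So the pencil converges in norm, locally uniformly in $\varsigma$, to $\big(DE_0;\ D\mathcal J-\varsigma D\mathcal N\big)$.

In the coordinates $w=\mathcal Ge+D\mathbf Wq$, this limit is the triangular operator
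$$(e,q)\mapsto\big(e;\ (DJ-\varsigma)q+D\mathcal J\,\mathcal Ge\big).$$
By the operator Rouché theorem [GS], characteristic values and their total multiplicities persist under such convergence. This gives three eigenvalues with $\varsigma=k(\mathrm v_j-c)+o(1)$.

Non-real speeds occur in conjugate pairs, so they produce an eigenvalue with positive real part. Finally, the map $v(\theta)\mapsto\overline{v(-\theta)}$ anticommutes with $A^\tau$, so the spectrum is invariant under $\lambda\mapsto-\bar\lambda$. If the speeds are real and distinct, this reflection must fix each of the three eigenvalues. They are then purely imaginary. ∎
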